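\documentclass[11pt]{amsart}

\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\F}{\mathbb{F}}

\numberwithin{equation}{section}

\begin{document}

\title{Optimal rank bounds for subgroups of a direct product}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a finite index subgroup $H$ of a direct product $G = A \times B$ of finitely generated groups, we bound the least number of generators of $H$ by
$$ d(H) = O\big(d(G)(m + n + \ell \min\{m,n,\ell\})\big), $$
where $m,n$ are the indices of the projections of $H$ to $A,B$, and $\ell$ is the composition length of the finite group over which $H$ is a fibre product. This is optimal for all $m,n,\ell$. The main step is to present the Ree groups ${}^2G_2(q)$ with a bounded number of relations. By the classification and earlier work, the same then holds for all finite simple groups, and Mann's conjecture on the relations of finite groups follows. For finitely presented $A,B$ we also give the optimal bound on the torsion in $H^{\ab}$.
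\end{abstract}

\maketitle

\section{Introduction}

Write $d(H)$ for the least number of generators of a group $H$. The rank gradient, introduced by Lackenby in \cite{L}, compares $d(H)$ with $[G:H]$ as $H$ runs through a sequence of finite index subgroups of a finitely generated group $G$. For $G = A \times B$, Nikolov, Shemtov and Shusterman proved in \cite{NSS} that $d(H)/[G:H]$ tends to $0$ whenever $[A : A \cap H]$ and $[B : B \cap H]$ tend to infinity. The ergodic counterpart of their theorem, that a product of two infinite groups has fixed price one, has since been proved by Khezeli in \cite{Kh} (see also \cite{BB, Sl}). It gives another proof of the vanishing for Farber sequences, but no rate. Here we find the true order of magnitude of $d(H)$.

Let $\pi_A, \pi_B$ be the projections of $G$. To a finite index subgroup $H$ we attach
\begin{equation} \label{DataEq}
m := [A : \pi_A(H)], \quad n := [B : \pi_B(H)], \quad Q := \frac{\pi_A(H)}{A \cap H} \cong \frac{\pi_B(H)}{B \cap H},
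\end{equation}
the isomorphism being Goursat's lemma. Then $[G:H] = mn|Q|$. Logarithms are to the base $2$, and $\ell(Q) \leq \log|Q|$ is the composition length of $Q$. Set
\begin{equation}
\Phi(m,n,\ell) := m + n + \ell \min\{m,n,\ell\}.
\end{equation}

\begin{thm} \label{Res}
There is an absolute constant $C$ such that for all finitely generated groups $A,B$ and every finite index subgroup $H$ of $G := A \times B$,
\begin{equation} \label{MainEq}
d(H) \leq C d(G) \Phi(m,n,\ell(Q)).
\end{equation}
In particular, if $k := \min\{[A : A \cap H], [B : B \cap H]\} \geq 2$, then
\begin{equation} \label{RateEq}
\frac{d(H)}{[G:H]} \leq 3C d(G) \frac{\log k}{k}.
\end{equation}
\end{thm}

Both bounds are optimal up to a constant factor, and \eqref{MainEq} is so for every triple $(m,n,\ell)$, as we show in Theorem \ref{LowerThm}. In the basic case $m=n=1$, the bound in \cite{NSS} is $d(H) = O(d(G)[G:H]^{3/7})$, while Theorem \ref{Res} gives $O(d(G)\log [G:H])$, and even $O(d(G))$ if $Q$ is simple.

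It was observed in \cite{NSS} that the logarithmic bound would follow from Mann's conjecture \cite{M} that a finite group $Q$ on $d$ generators can be defined by $O(d \log |Q|)$ relations. We prove a stronger form of this conjecture.

\begin{thm} \label{RelRes}
There is an absolute constant $C_0$ with the following properties.
\begin{enumerate}
\item Every finite simple group has a presentation with at most $C_0$ relations.
\item Every finite group $Q \neq 1$ has, on any $d$ elements generating it, a presentation with at most $(C_0+14)d\ell(Q)$ relations.
\end{enumerate}
\end{thm}

Part (1) cannot be avoided in a proof of Theorem \ref{Res}. Indeed, if $F$ is free of rank two and pairs $(g_i,h_i)$ generate the fibre product $F \times_Q F$, then the words $g_ih_i^{-1}$ are defining relators for $Q$.

Guralnick, Kantor, Kassabov and Lubotzky proved (1) in \cite{GKKL} with the possible exception of the Ree groups ${}^2G_2(q)$, and our contribution is this remaining family. For it, a bounded number of relations was known to suffice in the profinite category \cite{GKKL2}. Hulpke, Kassabov, Seress and Wilson have announced short presentations of the Ree groups in talks since 2020. According to \cite{GKL} that work has not appeared. We have not seen it, and do not know how many relations it uses.

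Our theorems depend on the classification of finite simple groups, but the treatment of the Ree groups is elementary. As in the work of Suzuki \cite{Suz} and of Hulpke and Seress \cite{HS} on the other twisted groups of rank one, we deduce all of Steinberg's relations from a few of them. We view these relations as triangles, show that one relation closes a positive proportion of all triangles, and close the rest by a density increment argument. The resulting constant is large, and we make no attempt to optimize it.

The torsion gradient of a product of finitely presented groups was also shown to vanish in \cite{NSS}. It is governed by the same function $\Phi$. We denote the torsion subgroup of an abelian group $M$ by $t(M)$.

\begin{thm} \label{TorRes}
Let $A,B$ be finitely presented groups and set $G := A \times B$. There is a constant $C_G$ such that every finite index subgroup $H$ of $G$ satisfies
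\begin{equation}
\log |t(H^{\ab})| \leq C_G \Phi(m,n,\log|Q|).
\end{equation}
\end{thm}

This is again optimal by Theorem \ref{LowerThm}. For $m=n=1$ it makes the torsion polynomial in the index, where \cite{NSS} gives $[G:H]^{O(\log [G:H])}$.

\section{Preliminaries}

Throughout, `bounded' means bounded by an absolute constant. For a finite group $Q$, let $r(Q)$ be the least number of relators in a finite presentation of $Q$. The following is standard.

\begin{prop} \label{ChangeProp}
Let $A = \langle a_1, \dots, a_d \rangle$ and let $\varphi \colon A \to Q$ be a surjection onto a finite group. Then $\Ker(\varphi)$ is the normal closure of at most $d + r(Q)$ elements. In particular, $Q$ has a presentation with at most $d + r(Q)$ relators on any $d$ generators.
\end{prop}

\begin{proof}
Take a presentation of $Q$ with $r(Q)$ relators, lift its generators to a tuple $Y$ in $A$, and choose words $w_i$ with $\varphi(a_i) = \varphi(w_i(Y))$. The relators evaluated at $Y$ and the elements $a_i^{-1}w_i(Y)$ lie in $\Ker(\varphi)$, and the quotient of $A$ by their normal closure has order at most $|Q|$.
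\end{proof}

We use Tits' description of the Ree groups, as given in \cite[Theorem 1.1]{DW}. Let $q = 3^{2e+1} > 3$, let $K := \F_q$, and let $\theta$ be the automorphism $a \mapsto a^{3^{e+1}}$ of $K$, so that $\theta^2 = 3$ in exponents. Let $U$ be the group on $K^3$ with product
\begin{equation} \label{ProdEq}
(a,b,c)(x,y,z) = (a+x,\ b+y+ax^\theta,\ c+z+ay-bx-ax^{\theta+1})
\end{equation}
and identity $1 = (0,0,0)$. Let $T \cong K^*$ consist of the automorphisms
\begin{equation}
\tau_t \colon (a,b,c) \mapsto (ta,\ t^{\theta+1}b,\ t^{\theta+2}c), \qquad t \in K^*.
\end{equation}
Define functions of $(a,b,c) \in U$ by
\begin{equation} \label{FunEq}
\begin{aligned}
\eta &:= b^\theta - a^{\theta+3}, & \xi &:= a^\theta \eta - c^\theta, \\
u &:= \eta + a^2b - ac, & v &:= \xi + ab^2 + bc, \\
f &:= a\xi + b\eta - a^2b^2 = av + bu, \qquad & N &:= f + c^2.
\end{aligned}
\end{equation}
The function $N$ vanishes only at $1$. The group $P := U \rtimes T$ acts from the right on $\Omega := U \cup \{\infty\}$, fixing $\infty$, with $U$ acting on itself by right multiplication. Let $\omega$ interchange $\infty$ and $1$, and act on the other points by
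\begin{equation} \label{OmegaEq}
\omega(a,b,c) = (-v/N,\ -u/N,\ -c/N).
\end{equation}
Then $\omega$ is an involution that inverts $T$, and $R := \langle P, \omega \rangle$ is the Ree group ${}^2G_2(q)$. It is doubly transitive on $\Omega$, and $P$ is the stabilizer of $\infty$.

Since $(\theta+1)(\theta-1) = 2$, $(2+\theta)(2-\theta) = 1$, and $-1$ is not a square in $K$,
\begin{equation} \label{OntoEq}
\{\pm t^{\theta+1} : t \in K^*\} = \{t^{\theta+2} : t \in K^*\} = K^*.
\end{equation}
Moreover $y^{\theta-1}$ determines $y \in K^*$ up to sign. By additivity, for $\mu,\nu,\kappa \in K$ with $(\mu,\nu) \neq (0,0)$ we thus have
\begin{equation} \label{ThreeEq}
|\{y \in K : \mu y^\theta + \nu y = \kappa\}| \leq 3.
\end{equation}

For systems of equations involving $\theta$ we use a device familiar from difference algebra. Let $X = (X_1,X_2,X_3)$ and $Y = (Y_1,Y_2,Y_3)$ be indeterminates, and extend $\theta$ to an endomorphism of $K(X,Y)$ by $X_i^\theta = Y_i$ and $Y_i^\theta = X_i^3$. The \emph{value at} $x \in K^3$ of a rational function is obtained by putting $X = x$ and $Y = x^\theta$. Taking values commutes with $\theta$, and the derivations $\partial/\partial X_i$ kill all cubes and the image of $\theta$.

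\begin{prop} \label{BezoutProp}
Let $F_1,F_2,F_3 \in K(X,Y)$ be written as quotients of polynomials of degree at most $D$. There are at most $27D^6$ points $x \in K^3$ at which the denominators do not vanish, $F_1 = F_2 = F_3 = 0$, and the matrix $J := (\partial F_i/\partial X_j)$ is invertible.
\end{prop}

\begin{proof}
We may replace the $F_i$ by their numerators. For each such $x$, the point $(x,x^\theta)$ is a common zero of the six polynomials $F_i, F_i^\theta$. Their Jacobian matrix with respect to $(X,Y)$ is block triangular with diagonal blocks $J$ and $J^\theta$, so this zero is isolated over the algebraic closure of $K$. By B\'ezout's theorem there are at most $D^3(3D)^3$ isolated zeros.
\end{proof}

\section{Presentations of the point stabilizer}

In this section we assume that $q > 27$ and show that $r(P)$ is bounded. Fix a generator $\zeta$ of $K^*$ and set $\tau := \tau_\zeta$. For $j = 1,2,3$ let $M_j$ be the additive group of $K$, with $\tau_t$ acting as multiplication by
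$$\chi_1(t) := t, \qquad \chi_2(t) := t^{\theta+1}, \qquad \chi_3(t) := t^{\theta+2}$$
respectively. The first lemma is Baumslag's trick \cite{Bau}, which is used in the same way in \cite{GKKL}.

\begin{lem} \label{BaumLem}
The group $M_j \rtimes T$ has a presentation with five relations on the generators $\tau$ and $y$, where $y \in M_j$ is the unit element of the field $K$.
\end{lem}

\begin{proof}
By \eqref{OntoEq}, $\gamma := \chi_j(\zeta)$ generates the field $K$, and $1 + \gamma = \epsilon\gamma^s$ for some integer $s$ and sign $\epsilon$. Let $\sum_i m_i Z^i$ be the minimal polynomial of $\gamma$ over $\F_3$. Writing $y_i := y^{\tau^i}$, we take the relations
\begin{equation}
\tau^{q-1} = y^3 = [y_0,y_1] = 1, \qquad y_s^\epsilon = y_0y_1, \qquad \prod_i y_i^{m_i} = 1.
\end{equation}
Suppose that $y_0, \dots, y_k$ commute in the presented group, where $k \geq 1$. Then so do $y_1, \dots, y_{k+1}$. Conjugating $[y_0^\epsilon,y_k^\epsilon] = 1$ by $\tau^s$ gives $[y_0y_1,y_ky_{k+1}] = 1$, whence $[y_0,y_{k+1}] = 1$. So the normal closure of $y$ is elementary abelian, and by the last relation its order is at most $q$.
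\end{proof}

For an element $x$ of a group containing $T$, write $x(t) := x^{\tau_t}$ for $t \in K^*$, and $x(0) := 1$. Given $t_1, \dots, t_7$ and $I \subseteq \{1,\dots,7\}$, write $t_I := \sum_{i \in I} t_i$. For $y \in M_j$ as above and $t_i \in K$ we have
\begin{equation} \label{CubicEq}
y(t_1 + \dots + t_7) \in \langle y(t_I) : |I| \leq 3 \rangle.
\end{equation}
Indeed, $\chi_j$ is a product of at most three additive maps, so each term in the expansion of $\chi_j(t_1 + \dots + t_7)$ involves at most three indices. The terms involving exactly the indices in $J$ add up to $\sum_{I \subseteq J} (-1)^{|J \setminus I|}\chi_j(t_I)$.

Let $W \subseteq K$ be the $\F_3$-span of $1, \zeta, \dots, \zeta^{12}$. The next lemma is in the spirit of the tameness criterion of Bieri and Strebel \cite{BS}.

\begin{lem} \label{CommLem}
Let $D$ be a group containing $T$, let $M \leq D$ be the image of a $T$-equivariant homomorphism from $M_j$, and let $y \in M$ be the image of the unit element of $K$. Suppose that $x \in D$ satisfies:
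\begin{enumerate}
\item $[x(s),y(t)] = 1$ for all $s,t \in W$;
\item $x(s_1 + \dots + s_7) \in \langle C_D(M),\ x(s_I) : |I| \leq 3 \rangle$ for all $s_1, \dots, s_7 \in W$.
\end{enumerate}
Then $x$ centralizes $M$.
\end{lem}

\begin{proof}
Choose distinct monic irreducible polynomials $\phi_1, \dots, \phi_7$ over $\F_3$, of degrees $1,1,1,2,2,2,3$. None of them vanishes at $\zeta$, and their product $\Pi$ has degree $12$. By partial fractions, a polynomial $p$ over $\F_3$ is a sum $p_1 + \dots + p_7$ with $p_i$ divisible by $\Pi/\phi_i$ and $\deg p_i \leq \max\{\deg p, 12\}$.

We show by induction on $k \geq 12$ that $x(p(\zeta))$ commutes with $y(g(\zeta))$ for all polynomials $p,g$ over $\F_3$ with $\deg p \leq 12$ and $\deg g \leq k$. The case $k = 12$ is (1). For $k > 12$ decompose $p$ and $g$ as above. If $|I|,|J| \leq 3$, there is an $l \notin I \cup J$, and $\phi_l$ divides both $p_I$ and $g_J$. Hence $[x(p_I(\zeta)),y(g_J(\zeta))]$ is a $T$-conjugate of
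$$\big[x\big((p_I/\phi_l)(\zeta)\big),\ y\big((g_J/\phi_l)(\zeta)\big)\big],$$
which is trivial by induction. By \eqref{CubicEq}, each $x(p_I(\zeta))$ with $|I| \leq 3$ commutes with $y(g(\zeta))$, and by (2) so does $x(p(\zeta))$. This completes the induction. Now take $p = 1$ and note that the elements $y(g(\zeta))$ generate $M$.
\end{proof}

\begin{prop} \label{BorelProp}
The group $P$ has a presentation with four generators, one of which is $\tau$, and a bounded number of relations.
\end{prop}

\begin{proof}
We define a group $D$ on generators $\tau,x,y,z$, mapping onto $P$ with $x,y,z$ going to $(1,0,0)$, $(0,1,0)$, $(0,0,1)$. First impose the relations of Lemma \ref{BaumLem} for $M_2 \rtimes T$ on $\tau,y$, and those for $M_3 \rtimes T$ on $\tau,z$. The $T$-conjugates of $y$ and of $z$ then generate subgroups $V_2$ and $V_3$ that map isomorphically onto $\{(0,b,0)\}$ and $\{(0,0,c)\}$. Next impose, for all $s,t \in W$,
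\begin{gather*}
[y(s),z(t)] = [x(s),z(t)] = 1, \qquad [x(s),y(t)] \in V_3, \\
x(s+t)^{-1}x(s)x(t) \in V_2V_3,
\end{gather*}
and require the five relators of $M_1 \rtimes T$, evaluated at $\tau,x$, to lie in $V_2V_3$. All this holds in $P$ by \eqref{ProdEq}. Each membership stands for one relation, which equates the given word with the element of $V_3$ or $V_2V_3$ having the same image in $P$. As $|W| \leq 3^{13}$, the number of relations is bounded.

We apply Lemma \ref{CommLem} three times. First, $y$ centralizes $V_3$, since (2) holds by \eqref{CubicEq}. So $V_2V_3$ is abelian. Second, $x$ centralizes $V_3$, since (2) now follows from the relations on $x(s+t)$. So $V_3 \lhd D$. Third, for the same reason $x$ centralizes the image of $V_2$ in $D/V_3$. Hence $V_2V_3$ is a normal subgroup of $D$ of order $q^2$, and $D/V_2V_3$ is a quotient of $M_1 \rtimes T$. Thus $|D| \leq |P|$.
\end{proof}

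\section{Upper bounds on the number of relations}

The group $\Gamma_0 := \langle P, \omega \mid \omega^2 = 1,\ \tau^\omega = \tau^{-1} \rangle$ maps onto $R$. We shall show that the kernel is normally generated by a bounded number of elements.

Let $\Gamma$ be any quotient of $\Gamma_0$ through which the map to $R$ factors. Consider the connected graph whose vertices are the cosets $P\gamma$ and whose edges are the pairs $\{P\gamma, P\omega\gamma\}$, for $\gamma \in \Gamma$. As $\omega$ normalizes $T$, the neighbours of $P$ are the cosets $P\omega g$ with $g \in U$. The equivariant map $P\gamma \mapsto \infty^\gamma$ sends $P\omega g$ to $g$, so it is a covering of the complete graph on $\Omega$. The kernel of $\Gamma \to R$ is transitive on each fibre.

\begin{defi}
A triangle (that is, a subset of size three) in $\Omega$ is \emph{closed} for $\Gamma$ if some lift of its boundary, and hence every lift, is a closed path. Set
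$$S = S(\Gamma) := \{1\} \cup \{g \in U \setminus \{1\} : \{\infty,1,g\} \text{ is closed}\}.$$
\end{defi}

The set of closed triangles is $R$-invariant. Hence a triangle $\{\infty,g,h\}$ is closed if and only if $gh^{-1} \in S$, the set $S \setminus \{1\}$ is invariant under $T$, $\omega$ and inversion, and every edge lies in exactly $|S|-1$ closed triangles.

\begin{lem} \label{TriLem}
The following hold.
\begin{enumerate}
\item If three of the triangles in a set of four points are closed, so is the fourth.
\item If $g,h \in S \setminus \{1\}$ and $gh^{-1} \in S$, then $\omega(g)\omega(h)^{-1} \in S$.
\item Any given triangle can be made closed by adding to $\Gamma$ one relation that holds in $R$. Closed triangles remain closed.
\item If $S = U$, then $\Gamma \cong R$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), the three triangles share a vertex. Lift the three edges at this vertex from a common starting point. The other endpoints are pairwise adjacent, and so form a closed lift of the fourth triangle. In (2) we may assume that $g \neq h$. Then $\{1,g,h\}$ is closed by (1), and we apply $\omega$. In (3), a lift of the boundary runs from a vertex $P\gamma$ to $P\gamma\kappa$ for some $\kappa \in \Ker(\Gamma \to R)$, and we add the relator $\kappa$. In (4), all triangles are closed. They generate the fundamental group of the complete graph, so the covering is trivial and $[\Gamma : P] = |\Omega| = [R:P]$.
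\end{proof}

Let $\Gamma_1$ be obtained from $\Gamma_0$ by closing the triangle $\{\infty,1,(0,0,1)\}$. Our first aim is to show that $S(\Gamma_1)$ has positive density in $U$. Put
\begin{equation}
\Sigma := \{(a,b,c) \in U : a \neq 0,\ f(a,b,c) = 0\}, \qquad \psi := \eta/a + ab.
\end{equation}
By \eqref{FunEq}, for all $a \neq 0$ and $b$ there is exactly one $c$ with $(a,b,c) \in \Sigma$. This $c$ is nonzero, since $c^2 = N$. (The set $\Sigma$ comes from the circles of the Ree geometry studied in \cite{HSV}.)

For $g = (a_1,b_1,c_1)$ and $h = (a_2,b_2,c_2)$ in $U$, we mark the values of functions at $g,h$ by the subscripts $1,2$, and write
$$\alpha := a_1 - a_2, \qquad \beta := b_1 - b_2, \qquad \Delta := a_1b_2 - a_2b_1.$$
Note that $\alpha b_i - \beta a_i = \Delta$ for $i = 1,2$. By \eqref{ProdEq},
\begin{equation} \label{QuotEq}
gh^{-1} = (\alpha,\ \beta - \alpha a_2^\theta,\ c_1 - c_2 - \Delta).
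\end{equation}

\begin{lem} \label{SigmaLem}
We have $\Sigma \subseteq S(\Gamma_1)$, and for $g,h \in \Sigma$,
\begin{equation} \label{KeyEq}
f(gh^{-1}) = \Delta(\psi_2 - \psi_1 - \Delta).
\end{equation}
\end{lem}

\begin{proof}
For any $g,h \in U$ we have $\Delta^\theta = a_1^\theta\eta_2 - a_2^\theta\eta_1 - a_1^\theta a_2^\theta\alpha^3$, so \eqref{QuotEq} gives
\begin{align*}
\eta(gh^{-1}) &= \eta_1 - \eta_2 + \alpha^3a_2^\theta, \\
\xi(gh^{-1}) &= \xi_1 - \xi_2 + a_2^\theta(\eta_1 - \eta_2) - \alpha^3a_2^{2\theta}.
\end{align*}
As the characteristic is $3$, it follows that
\begin{equation} \label{GenfEq}
f(gh^{-1}) = \alpha(\xi_1 - \xi_2) + \beta(\eta_1 - \eta_2) - \alpha^2\beta^2.
\end{equation}
If $g,h \in \Sigma$, then $\xi_i = a_ib_i^2 - b_i\eta_i/a_i$, and the right hand side becomes
$$\Delta(\eta_2/a_2 - \eta_1/a_1) + \alpha(a_1b_1^2 - a_2b_2^2 - \alpha\beta^2).$$
The second summand equals $-\alpha(b_1+b_2)\Delta = (a_2b_2 - a_1b_1 - \Delta)\Delta$, and \eqref{KeyEq} follows.

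By \eqref{OntoEq}, $S = S(\Gamma_1)$ contains the subgroup $\{(0,0,c)\}$. For $t \in K$ set $p(t) := (t,0,-t^{\theta+2})$. Since $\omega(0,0,c) = p(c^{\theta-2})$ for $c \neq 0$, Lemma \ref{TriLem} (2) shows that $p(t)p(s)^{-1} \in S$ for all $s,t \in K^*$. The same holds if $st = 0$, by invariance under $\omega$ and inversion. As $\xi(p(t)) = 0$ for all $t$, \eqref{GenfEq} gives $f(p(t)p(s)^{-1}) = 0$. The first two coordinates of $p(t)p(s)^{-1}$ are $t-s$ and $-(t-s)s^\theta$, and these run through all pairs $(a,b)$ with $a \neq 0$. Hence $\Sigma \subseteq S$.
\end{proof}

Call a pair $(g,h)$ \emph{regular} if $g,h,gh^{-1} \in \Sigma$ and $\Delta\psi_1\psi_2\psi(gh^{-1}) \neq 0$.

\begin{lem} \label{CountLem}
There are at least $(q-1)(q-3)(q-24)/2$ regular pairs.
\end{lem}

\begin{proof}
There are $(q-1)(q-3)/2$ pairs $a_1,a_2 \in K^*$ for which $a_1\alpha$ is a nonzero square. Fix one. Since $-1$ is not a square, $a_1 + a_2 \neq 0$. Elements $g,h \in \Sigma$ with these first coordinates are determined by $b_1,b_2$. By \eqref{KeyEq}, $gh^{-1} \in \Sigma$ provided that $\psi_2 - \psi_1 = \Delta$, that is,
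\begin{equation} \label{AddEq}
b_1^\theta/a_1 + \alpha b_1 - a_1^{\theta+2} = b_2^\theta/a_2 - \alpha b_2 - a_2^{\theta+2}.
\end{equation}
The additive map $b \mapsto b^\theta/a_1 + \alpha b$ is injective, because $b^{\theta-1}$ is a square for $b \neq 0$ and $-a_1\alpha$ is not. So \eqref{AddEq} has exactly one solution $b_1$ for every $b_2$.

We use \eqref{ThreeEq} to count the solutions that are not regular. At most $3$ have $\psi_2 = 0$. If $\psi_1 = 0$, there are at most $3$ choices of $b_1$, and at most $3$ choices of $b_2$ for each. If $\Delta = 0$, then $b_i = ya_i$ for some $y$, whose coefficient in \eqref{AddEq} is $\alpha(a_1+a_2) \neq 0$. This gives at most $3$ solutions. If $\psi(gh^{-1}) = 0$, there are at most $3$ choices of $\beta$. After substituting $b_1 = b_2 + \beta$, the coefficient of $b_2$ in \eqref{AddEq} is $2\alpha \neq 0$, so this gives at most $9$ solutions. In total we discard at most $24$ of the $q$ solutions.
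\end{proof}

\begin{lem} \label{FibreLem}
For every $w \in U$, the number of regular pairs $(g,h)$ with $\omega(g)\omega(h)^{-1} = w$ is bounded.
\end{lem}

\begin{proof}
Such a pair is determined by $x := \omega(h)$, since $\omega(g) = wx$. Reading the formulas \eqref{ProdEq}, \eqref{FunEq}, \eqref{OmegaEq} and \eqref{QuotEq} in $K(X,Y)$, define
$$F_1 := f(wX), \qquad F_2 := f(X), \qquad F_3 := f\big(\omega(wX)\omega(X)^{-1}\big).$$
These are quotients of polynomials of bounded degree. The denominators are products of powers of $N(X)$, $N(wX)$ and their images under $\theta$, so they do not vanish at $x$. By Proposition \ref{BezoutProp} it suffices to show that the $F_i$ vanish at $x$ and that $J = (\partial F_i/\partial X_j)$ is invertible there.

At a point $(a,b,c) \in \Sigma$ we have $N = c^2$, $u = a(\psi-c)$ and $v = -b(\psi-c)$. Its image under $\omega$ is therefore
\begin{equation} \label{StarEq}
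(a^*,b^*,c^*) = \big(b(\psi-c)/c^2,\ -a(\psi-c)/c^2,\ -1/c\big).
\end{equation}
As $\omega^2 = 1$, \eqref{OmegaEq} shows that the values of $N,v,u,f$ at this image are
\begin{equation} \label{StarValEq}
N^* = 1/c^2, \qquad v^* = -a/c^2, \qquad u^* = -b/c^2, \qquad f^* = 0.
\end{equation}
Thus $F_1$ and $F_2$ vanish at $x$. So does $F_3$, since $gh^{-1} \in \Sigma$.

All differentials below are taken with respect to $X$, so cubes and images of $\theta$ behave as constants. In particular $d\xi = d\eta = 0$, and
\begin{equation} \label{DiffEq}
df = (v - bc)\,da + (u + ac)\,db, \qquad \frac{\partial (v,u,N)}{\partial c} = (b,-a,2c).
\end{equation}
At a point of $\Sigma$ this reads $df = \psi \cdot (a\,db - b\,da)$. At its image \eqref{StarEq}, the two coefficients of $df$ are $v^* - b^*c^* = -a\psi/c^3$ and $u^* + a^*c^* = -b\psi/c^3$. The first two coordinates of $wX$ have differentials $dX_1$ and $dX_2$. So at $x$,
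\begin{equation} \label{TwoRowsEq}
dF_i = -\psi_ic_i^{-3}(a_i\,dX_1 + b_i\,dX_2), \qquad i = 1,2.
\end{equation}

It remains to find $\partial F_3/\partial X_3$. By \eqref{StarEq}--\eqref{DiffEq}, the derivatives of $-v/N$ and $-u/N$ with respect to the third coordinate, at the point \eqref{StarEq}, are
$$-\frac{b^*}{N^*} + \frac{2c^*v^*}{(N^*)^2} = (\psi+c)a, \qquad \frac{a^*}{N^*} + \frac{2c^*u^*}{(N^*)^2} = (\psi+c)b.$$
Denote $\partial/\partial X_3$ at $x$ by a dot, and regard $a_i,b_i$ as the coordinates of $\omega(wX)$ and $\omega(X)$. Both $X$ and $wX$ have derivative $(0,0,1)$, so $\dot a_i = \lambda_ia_i$ and $\dot b_i = \lambda_ib_i$, where $\lambda_i := \psi_i + c_i$. From \eqref{QuotEq} and the form of $df$ on $\Sigma$ we get
$$\dot F_3 = \psi(gh^{-1})(\alpha\dot\beta - \beta\dot\alpha) = \psi(gh^{-1})\Delta(\lambda_1 - \lambda_2).$$
As $\Delta \neq 0$, \eqref{KeyEq} gives $\lambda_1 - \lambda_2 = c_1 - c_2 - \Delta$. This is the third coordinate of $gh^{-1} \in \Sigma$, so it is nonzero. Together with \eqref{TwoRowsEq} we obtain
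\[
\det J = \psi_1\psi_2\psi(gh^{-1})\Delta^2\,\frac{c_1 - c_2 - \Delta}{(c_1c_2)^3} \neq 0. \qedhere
\]
\end{proof}

By Lemmas \ref{TriLem} (2) and \ref{SigmaLem}, $\omega(g)\omega(h)^{-1} \in S(\Gamma_1)$ for every regular pair. Lemmas \ref{CountLem} and \ref{FibreLem} therefore give the following.

\begin{cor} \label{DenseCor}
There is an absolute constant $\delta > 0$ with $|S(\Gamma_1)| \geq \delta q^3$.
\end{cor}

The density increment rests on a principle of additive combinatorics: a set that is nearly closed under products is nearly a subgroup.

\begin{lem} \label{IncLem}
Suppose that $S = S(\Gamma)$ satisfies $2q^2 \leq |S| < q^3$. By adding to $\Gamma$ one relation that holds in $R$, we can increase $|S|$ by at least $|S|^2/(31q^3)$.
\end{lem}

\begin{proof}
Choose $g \in U \setminus S$ for which $\mu := |S \cap Sg|$ is maximal. Every $x \in S \cap Sg$ differs from $1$ and $g$. The triangles $\{\infty,1,x\}$ and $\{\infty,g,x\}$ are closed, while $\{\infty,1,g\}$ is not. By Lemma \ref{TriLem} (1), $\{1,g,x\}$ is not closed, but it becomes closed once we close $\{\infty,1,g\}$. So one relation adds at least $\mu$ closed triangles on the edge $\{1,g\}$, and hence increases $|S|$ by at least $\mu$.

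To estimate $\mu$, put $\|h\| := |Sh \setminus S|$ for $h \in U$. This function is invariant under $T$ and inversion, and $\|hh'\| \leq \|h\| + \|h'\|$. Counting the pairs of elements of $S$ whose product is not in $S$, we get
$$\sum_{s \in S} \|s\| = \sum_{h \in U \setminus S} |S \cap Sh| \leq \mu q^3.$$
At least half of the elements of $S$ have a nonzero first coordinate, so there is an $s = (a,b,c) \in S$ with $a \neq 0$ and $\|s\| \leq 2\mu q^3/|S|$.

Take $t \in K \setminus \F_3$. By \eqref{ProdEq}, $s' := [s,s^{\tau_t}]$ has the form $(0,b',c')$ with $b' = a^{\theta+1}(t^\theta - t) \neq 0$, and $s'' := [s,s'] = (0,0,2ab')$. By \eqref{OntoEq}, every element of $U$ is a product of at most one $T$-conjugate of each of $s$, $(s')^{\pm 1}$ and $s''$. It is thus a product of at most $1 + 4 + 10$ conjugates of $s^{\pm 1}$ under $T$. Hence
$$|S| - \mu = \|g\| \leq 15\|s\| \leq 30\mu q^3/|S|,$$
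and so $|S|^2 \leq 31\mu q^3$.
\end{proof}

We can now prove Theorem \ref{RelRes}.

\begin{proof}
By \cite[Theorem A]{GKKL}, the nonabelian finite simple groups other than ${}^2G_2(q)$ have presentations with a bounded number of relations. So for (1) it suffices to treat $R$, and by discarding finitely many groups we may assume that $q > \max\{27, 2/\delta\}$. The group $\Gamma_1$ has a bounded number of relations by Proposition \ref{BorelProp}. By Corollary \ref{DenseCor} and Lemma \ref{IncLem}, after adding at most $31/\delta^2$ relations we reach a group $\Gamma$ with $S(\Gamma) = U$. By Lemma \ref{TriLem} (4), $\Gamma \cong R$.

For (2) we follow the reduction in \cite{M}. Let $\rho(Q)$ be the least number of relators needed on the given $d$-tuple $X$ of generators. A minimal normal subgroup $M$ of $Q$, abelian or not, is a direct product $E_1 \times \dots \times E_k$ of $Q$-conjugates of a simple group $E_1$. Finite simple groups are $2$-generated, so we can take a generating pair $Y_1$ of $E_1$ and a conjugate $Y_i$ of it generating $E_i$. Let $Y$ be the union of these pairs. On $X \cup Y$ impose:
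\begin{itemize}
\item $\rho(Q/M)$ relations expressing the relators of $Q/M$ as words in $Y$;
\item $4dk$ relations expressing $y^x$ and $y^{x^{-1}}$ as words in $Y$, for $x \in X$, $y \in Y$;
\item at most $2k$ relations expressing each $Y_i$ as the conjugate of $Y_1$ by a word in $X$;
\item at most $4k$ relations saying that $Y_1$ commutes with $Y_i$ for $i > 1$;
\item at most $C_0 + 2$ relations defining $E_1$ on $Y_1$ (Proposition \ref{ChangeProp}).
\end{itemize}
In the presented group, $\langle Y \rangle$ is normal of index at most $|Q/M|$. The subgroup $\langle Y_1 \rangle$ has order at most $|E_1|$ and is normal in $\langle Y \rangle$, so the same is true of its conjugates $\langle Y_i \rangle$. Thus $|\langle Y \rangle| \leq |M|$, and we have presented $Q$. By Proposition \ref{ChangeProp},
$$\rho(Q) \leq \rho(Q/M) + d + 4dk + 6k + C_0 + 2 \leq \rho(Q/M) + (C_0+13)dk.$$
Since $\ell(Q) = \ell(Q/M) + k$ and the trivial group has $\rho \leq d$, induction gives $\rho(Q) \leq d + (C_0+13)d\ell(Q)$, which implies (2).
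\end{proof}

\section{Upper bounds on the number of generators}

Keep the notation of \eqref{DataEq}, and write $A_1 := \pi_A(H)$, $B_1 := \pi_B(H)$. By Schreier's formula,
\begin{equation} \label{SchreierEq}
d(A_1) \leq d(G)m, \qquad d(B_1) \leq d(G)n.
\end{equation}
The group $Q$ is a quotient of both $A_1$ and $B_1$, and $d(Q) \leq 2\ell(Q)$, so
\begin{equation} \label{dQEq}
d(Q) \leq 2d(G)\min\{m,n,\ell(Q)\}.
\end{equation}
The next lemma is essentially in \cite{NSS}. A slightly sharper form is given in the appendix to \cite{Fu}.

\begin{lem} \label{GenLem}
We have $d(H) \leq 2d(A_1) + d(B_1) + r(Q)$.
\end{lem}

\begin{proof}
By Proposition \ref{ChangeProp}, $A \cap H$ is the normal closure in $A_1$ of at most $d(A_1) + r(Q)$ elements. Let $L \leq H$ be generated by these, together with lifts to $H$ of $d(A_1)$ generators of $A_1$ and of $d(B_1)$ generators of $B_1$. Since $\pi_A(L) = A_1$, the subgroup $A \cap L$ is normal in $A_1$, so it equals $A \cap H = \Ker(\pi_B|_H)$. As $\pi_B(L) = B_1$, we conclude that $L = H$.
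\end{proof}

Theorem \ref{Res} now follows.

\begin{proof}
By Theorem \ref{RelRes} (2) and \eqref{dQEq},
$$r(Q) \leq 2(C_0+14)d(G)\ell(Q)\min\{m,n,\ell(Q)\}.$$
With Lemma \ref{GenLem} and \eqref{SchreierEq} this gives \eqref{MainEq} for $C := 2(C_0+14)$. For \eqref{RateEq} we may assume that $m \leq n$. Then $k = m|Q|$ and $[G:H] = nk$, while $\Phi(m,n,\ell(Q)) \leq 2n + n\log k \leq 3n\log k$.
\end{proof}

\section{Lower bounds on the number of generators}

For $m = n = 1$, a logarithmic lower bound on $d(H)$ was obtained in \cite{NSS} from the lower $p$-central series. Wreath products let us treat all values of the parameters, and the torsion as well, inside a single group. Let $F_i$ be the free group of rank $i$, and $\mathbb{Z}_i$ the cyclic group of order $i$.

\begin{thm} \label{LowerThm}
Let $A = B = F_2 * \mathbb{Z}_2$. For all positive integers $m,n,\ell$ there is a subgroup $H \leq A \times B$ whose projections have indices $m,n$, for which $|Q| \leq 2^\ell$ and
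\begin{equation}
\min\{d(H),\ \log|t(H^{\ab})|\} \geq \Phi(m,n,\ell)/9.
\end{equation}
\end{thm}

\begin{proof}
Set $e := \min\{m,n,\ell\}$, let $j \geq 0$ be maximal with $e2^j + j \leq \ell$, and put $k := 2^j$. Then $\ell < 2ek + j + 1 \leq 3ek$. Let $V$ be the free $\F_2[\mathbb{Z}_k]$-module of rank $e$, and set $Q := V \rtimes \mathbb{Z}_k$. We have $|Q| \leq 2^\ell$ and $d(Q) \leq e+1$.

The extension splits and $H_i(\mathbb{Z}_k,V) = 0$ for $i > 0$, so the Lyndon--Hochschild--Serre spectral sequence identifies the integral homology group $H_2(Q)$ with the coinvariants of $\mathbb{Z}_k$ in $\Lambda^2V$. A generator of $\mathbb{Z}_k$ acts on $\Lambda^2V$ with unipotent Jordan blocks of size at most $k$. Hence $H_2(Q)$ is an elementary abelian $2$-group of rank at least $\binom{ek}{2}/k = e(ek-1)/2$.

Take subgroups $F_{m+1}, F_{n+1} \leq F_2$ of indices $m,n$, map both onto $Q$, and let $H_0 \leq F_2 \times F_2$ be the fibre product. Let $H$ be the preimage of $H_0$ under the retraction $A \times B \to F_2 \times F_2$. Its invariants \eqref{DataEq} are $m,n,Q$.

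With $L := \Ker(F_{m+1} \to Q)$ we have $H_0 \cong L \rtimes F_{n+1}$, so $L/[L,F_{m+1}]$ is a direct summand of $H_0^{\ab}$. By Hopf's formula it contains $H_2(Q)$. As $H_0$ is a retract of $H$, the group $H_2(Q)$ embeds in $H^{\ab}$.

By the Kurosh theorem, $A_1$ is the free product of $F_{m+1}$ with $m$ conjugates of $\mathbb{Z}_2$, and similarly for $B_1$. The resulting $m+n$ involutions lie in $H$. They are independent in $(A_1 \times B_1)^{\ab}$, and hence in $H^{\ab}$.

So $H^{\ab}$ contains an elementary abelian $2$-group whose rank $s$ is at least $\max\{m+n,\ e(ek-1)/2\}$. Finally, $e\ell \leq 3e^2k \leq 6s + 3e \leq 8s$, so that $\Phi(m,n,\ell) \leq 9s$.
\end{proof}

Taking $m = n = 1$ and $\ell \to \infty$, we see that the rate in \eqref{RateEq} is optimal too.

\section{Upper bounds on torsion in the abelianization}

As in \cite{NSS}, the torsion is controlled by the Schur multiplier of $Q$. We gain by using a bound on the multiplier that takes $d(Q)$ into account. For $p$-groups, bounds of this kind go back to \cite{GNY}.

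\begin{lem} \label{SchurLem}
Every finite group $Q$ satisfies $|H_2(Q)| \leq |Q|^{d(Q)+1}$.
\end{lem}

\begin{proof}
We use induction on $|Q|$. For a minimal normal subgroup $M$, the Lyndon--Hochschild--Serre spectral sequence gives
$$|H_2(Q)| \leq |H_2(Q/M)| \cdot |H_1(Q/M,M^{\ab})| \cdot |H_2(M)_Q|.$$
The middle group is a subquotient of $(M^{\ab})^{d(Q)}$, so it suffices to show that $|H_2(M)_Q| \leq |M|$. If $M$ is abelian, it is a cyclic $\mathbb{Z}Q$-module. Then $(M \otimes M)_Q$ is a quotient of $M$, and it maps onto $H_2(M)_Q$. Otherwise $M = E^k$ with $E$ nonabelian simple, $H_2(M) = H_2(E)^k$, and $|H_2(E)| \leq |E|$ by the list of multipliers of the finite simple groups in \cite{Atlas}.
\end{proof}

\begin{lem} \label{TorLem}
Let $H$ be a finite index subgroup of a direct product $A \times B$ of finitely generated groups. Then
\begin{equation} \label{TorEq}
|t(H^{\ab})| \leq |t(A_1^{\ab})| \cdot |t(B_1^{\ab})| \cdot |Q|^{d(Q)+1}.
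\end{equation}
\end{lem}

\begin{proof}
Set $A_0 := A \cap H$. Since $[A_0,H] = [A_0,A_1]$, we have an exact sequence
$$A_0/[A_0,A_1] \longrightarrow H^{\ab} \longrightarrow B_1^{\ab} \longrightarrow 0.$$
The kernel of $H^{\ab} \to A_1^{\ab} \times B_1^{\ab}$ is therefore an image of $(A_0 \cap [A_1,A_1])/[A_0,A_1]$. By the five-term exact sequence, the latter group is an image of $H_2(Q)$. Now apply Lemma \ref{SchurLem}.
\end{proof}

To deduce Theorem \ref{TorRes}, suppose that $A,B$ are finitely presented, and let implied constants depend on $G$. The Reidemeister--Schreier presentation of $A_1$ has $O(m)$ generators and relators of length $O(1)$. Hadamard's inequality for the minors of its relation matrix gives $\log|t(A_1^{\ab})| = O(m)$. Likewise $\log|t(B_1^{\ab})| = O(n)$. By \eqref{dQEq}, the logarithm of the last factor in \eqref{TorEq} is $O(\min\{m,n,\log|Q|\} \cdot \log|Q|)$, and the theorem follows.

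\end{document}
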